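# Endpoint Fourier restriction for convex curves and for orthonormal systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endpoint Fourier extension estimate with affine arclength measure for every convex $C^n$ curve in $\mathbb R^n$, $n\ge3$, with a constant depending only on $n$. This extends Sjölin's 1974 theorem on convex plane curves to all dimensions. It also answers the question of Bak, Oberlin and Seeger on the endpoint for polynomial curves, with the sharp dependence on the degree. We then prove the sharp estimate for orthonormal systems on the same class of curves. In particular, the conjecture of Cuenin, Denson and Hickman holds in every dimension, including all endpoints.

## 1. Introduction

Let $I$ be an open interval and $\gamma\in C^n(I;\mathbb R^n)$, $n\ge2$. Put
$$\kappa=\frac{n(n+1)}2,\qquad p_n=\kappa+1,\qquad q_n=2\kappa,\qquad \tau=\det(\gamma',\dots,\gamma^{(n)}).$$
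The affine arclength measure is $d\mu=|\tau|^{1/\kappa}dt$. Define
$$Tf(x)=\int_I e^{2\pi i x\cdot\gamma(t)}f(t)\,dt,\qquad Eg(x)=\int_I e^{2\pi i x\cdot\gamma(t)}g(t)\,d\mu(t).$$
These are first defined for compactly supported functions and then extended by continuity. The affine restriction problem asks for classes of curves on which
$$\|Eg\|_{L^q(\mathbb R^n)}\le C\|g\|_{L^p(\mu)},\qquad 1\le p<p_n,\quad q=\kappa p', \tag{1}$$
holds with a uniform constant. The endpoint form is
$$\|Eg\|_{L^{p_n,\infty}(\mathbb R^n)}\le C\|g\|_{L^{p_n}(\mu)}. \tag{2}$$
It implies (1) by Marcinkiewicz interpolation with the trivial $L^1\to L^\infty$ bound. Both inequalities are invariant under reparametrization and under invertible affine maps.

### Previous results

For $n=2$, Sjölin [Sj] proved (1) for all graphs of convex $C^2$ functions, with a constant depending only on $p$. Estimate (2) is false in the plane [BCSS].

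For $n\ge3$, Drury [Dr] proved (1) for compact nondegenerate curves, after work of Prestini and Christ [Ch]. Results for degenerate curves have required special structure.

- Stovall [St] proved (1) uniformly for polynomial curves of bounded degree, extending Dendrinos and Wright [DW]. Dendrinos and Müller [DM] treated curves of finite type locally.
- Bak, Oberlin and Seeger proved (2) for nondegenerate curves [BOS1], and for monomial curves and polynomial curves of the form $(t,\dots,t^{n-1},P(t))$ [BOS3]. They asked for (2) for general polynomial curves. The question is raised again in [St].
- For curves $(t,\dots,t^{n-1},\varphi(t))$, uniform results are known under additional hypotheses on $\varphi$ [BOS2, Ob, DS]. For example, Oberlin [Ob] obtained the range $p<n+2$ when the derivatives of $\varphi$ up to order $n+2$ are positive.
- Jesurum [Je] treated arbitrary sufficiently smooth compact curves, either with a damped measure or off the line $q=\kappa p'$. His constants depend on the curve.

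Cuenin, Denson and Hickman [CDH1] recently initiated the theory for orthonormal systems. Let $\gamma$ be nondegenerate on $[-2,2]$, let $\chi$ be a cutoff supported in $[-1,1]$, and let $(g_j)$ be orthonormal in $L^2(\mathbb R)$. They conjectured that
$$\Big\|\sum_j\nu_j|T(\chi g_j)|^2\Big\|_{L^{q/2}(\mathbb R^n)}\le C_{\gamma,\chi}\|\nu\|_{\ell^r},\qquad q\ge q_n,\quad 1\le r\le \frac q{2n}, \tag{3}$$
and showed that this range would be optimal. They proved (3) for $n\ge3$, $q>q_n$ and $r<2q/q_n$, which is sharp up to endpoints only when $n=3$. In [CDH2] they proved it for $q>q_n$ when the $g_j$ are direction-separated wave packets. The case $n=2$ is due to Frank and Sabin [FS].

### New results

Call $\gamma$ **convex** if $\ell\circ\gamma$ changes sign at most $n$ times for every affine function $\ell$ on $\mathbb R^n$. This includes every curve that meets each hyperplane for at most $n$ parameter values, which is the classical notion. The torsion $\tau$ may vanish. We say that $\gamma$ *consists of $N$ convex arcs* if deleting $N-1$ points of $I$ leaves intervals on which $\gamma$ is convex.

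**Theorem 1.** *Let $n\ge3$, and let $\gamma\in C^n(I;\mathbb R^n)$ consist of $N$ convex arcs. Then (2) holds with $C=C_nN^{1/p_n'}$, and (1) holds with $C=C_{n,p}N^{1/p'}$.*

**Theorem 2.** *Let $n\ge2$, and let $\gamma\in C^n(I;\mathbb R^n)$ consist of $N$ convex arcs. For every orthonormal system $(g_j)$ in $L^2(\mu)$ and all complex $(\nu_j)$,*
$$\Big\|\sum_j\nu_j|Eg_j|^2\Big\|_{L^{n(n+1)/2}(\mathbb R^n)}\le C_nN^2\,\|\nu\|_{\ell^{(n+1)/2}}.$$

**Corollary 3.** *The Cuenin–Denson–Hickman conjecture (3) is true for all $n\ge2$. It suffices that $\gamma\in C^n$ and that $\chi$ is bounded.*

**Corollary 4.** *Theorems 1 and 2 apply to the following curves, with the stated bounds on $N$.*

1. *Curves whose components are polynomials or rational functions of degree at most $D$: $N\le C_nD$.*
2. *Curves on $(0,\infty)$ whose components are linear combinations of at most $D$ arbitrary real powers of $t$: $N\le C_nD^n$.*
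3. *Curves $(t,\dots,t^{n-1},\varphi(t))$ with $\varphi\in C^n$ and $\varphi^{(n)}\ge0$: $N=1$.*

These results are sharp in several respects. The strong type estimate fails at $p_n$, even for the moment curve [ACK]. No essentially larger measure can replace $\mu$ [BOS3, Proposition 2.1]. The exponent $(n+1)/2$ is optimal by the examples of [CDH1].

The powers of $N$ in Theorem 1 are also optimal, as are the resulting powers of the degree. To see this, take $g=1$ and $\gamma=(P,P^2,\dots,P^n)$ on $(-1,1)$, where $P$ is the Chebyshev polynomial of degree $N$. This curve traverses a fixed arc $N$ times.

### Method

As in the work of Prestini and Christ, we apply Plancherel's theorem to $n$-fold products. We use neither Drury's offspring curves nor a pointwise geometric inequality of Dendrinos–Wright type.

Instead, we parametrize the curve by the mass of $g$. If $Eg(x)$ is large, then several separated arcs, depending on $x$, each make a large contribution. A Rademacher–Menshov argument removes the dependence on $x$. We also split the curve into level sets of its Wronskians. These are merely measurable sets, but a positive integral formula for the Jacobian gives an estimate for each pair of them, with exponential off-diagonal decay. Decompositions into intervals according to the size of the torsion or the Wronskians appear in [St, Je], and off-diagonal decay is central in [St].

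Theorem 2 uses the broad–narrow argument of Bourgain and Guth [BG], applied to curves in [HL, CDH2]. We combine it with an equal-mass partition in the style of Christ and Kiselev [CK], and obtain transversality from a theorem of Forster [Fo].

Implicit constants, and constants $c>0$, depend only on $n$. We write $V(y_1,\dots,y_m)=\prod_{i<j}(y_j-y_i)$.

## 2. Pólya arcs

This section uses classical facts about Chebyshev systems; see [KS], and [DrM, DW] for their use in restriction theory. We include the proofs.

For $v\in C^{m-1}(I;\mathbb R^m)$, let $W_j=W(v_1,\dots,v_j)$ be the Wronskian of the first $j$ components. Call $v$ a *Pólya system* if $W_1,\dots,W_m$ have no zeros. After changing the signs of some components, we always assume that all $W_j>0$. With $W_0=\sigma_0=1$, put
$$\sigma_j=W_j/W_{j-1},\qquad \rho_j=\sigma_j/\sigma_{j-1}.$$

A *pattern* with top row $t_1<\dots<t_m$ is an array $(t_{r,i})$, $1\le r\le m$, $1\le i\le m+1-r$, such that
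$$t_{1,i}=t_i,\qquad t_{r,i}<t_{r+1,i}<t_{r,i+1}.$$

**Lemma 5.** *Let $v$ be a Pólya system and $t_1<\dots<t_m$. Then*
$$\det(v(t_1),\dots,v(t_m))=\int\prod_{r,i}\rho_r(t_{r,i})\prod_{r\ge2,\,i}dt_{r,i}>0, \tag{4}$$
*where the integral is over the patterns with this top row. Every nontrivial linear combination of the $v_j$ has at most $m-1$ zeros. For $0\le k<m$, the function $W(v_1,\dots,v_k,v_m)$ has at most $m-k-1$ zeros.*

*Proof.* Put $\tilde v_j=(v_{j+1}/v_1)'$. Then
$$W(v_1,\dots,v_j)=v_1^j\,W(\tilde v_1,\dots,\tilde v_{j-1}).$$
So $\tilde v$ is a Pólya system with $\tilde\rho_j=\rho_{j+1}$, and $\rho_1=v_1$. Dividing column $i$ by $v_1(t_i)$ and subtracting consecutive columns gives
$$\det(v(t_i))_{i\le m}=\prod_iv_1(t_i)\int_{t_1}^{t_2}\!\!\cdots\!\int_{t_{m-1}}^{t_m}\det(\tilde v(s_i))_{i\le m-1}\,ds .$$
Formula (4) follows by induction, and it implies the second assertion. The third follows by induction on $k$, because $W(v_1,\dots,v_k,v_m)=v_1^{k+1}W(\tilde v_1,\dots,\tilde v_{k-1},\tilde v_{m-1})$. ∎

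Taking $v_j=t^{j-1}/(j-1)!$, for which all $\rho_j=1$, we obtain:
$$\text{the patterns with top row }(y_1,\dots,y_m)\text{ have volume }c_mV(y_1,\dots,y_m). \tag{5}$$

Call $\gamma$ a *Pólya arc* if $\gamma'$ is a Pólya system. In that case $\sigma_j$ and $\rho_j$ refer to $\gamma'$, so that $\tau=\sigma_1\cdots\sigma_n$. Pólya arcs are convex, by Lemma 5 and Rolle's theorem. A smooth change of parameter $t=\theta(s)$ multiplies $W_j$ by $(\theta')^{j(j+1)/2}$, so it preserves the class of Pólya arcs. Write
$$J(t)=\det(\gamma'(t_1),\dots,\gamma'(t_n)),\qquad \Phi(t)=\gamma(t_1)+\dots+\gamma(t_n).$$

**Lemma 6.** *Let $\gamma$ be a Pólya arc. If $H$ is integrable and vanishes outside $\{t\in I^n:t_1<\dots<t_n\}$, then*
$$\int_{\mathbb R^n}\Big|\int e^{2\pi ix\cdot\Phi(t)}H(t)\,dt\Big|^2dx=\int\frac{|H(t)|^2}{J(t)}\,dt .$$

*Proof.* By Plancherel's theorem and a change of variables, it suffices to show that $\Phi$ is injective on increasing tuples. We follow Steinig's argument (see [DrM]). For distinct increasing tuples $s,t$,
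$$\Phi(t)-\Phi(s)=\int f\gamma',\qquad f(y)=\#\{i:t_i>y\}-\#\{i:s_i>y\}.$$
Here $f$ is a nonzero, compactly supported, integer-valued step function of total variation at most $2n$. Hence $\{f\ne0\}$ is a union of at most $n$ intervals on each of which $f$ has one sign. Subdivide these to get exactly $n$ intervals $B_1<\dots<B_n$. The vectors $\int_{B_i}|f|\gamma'$ have determinant
$$\int_{B_1\times\dots\times B_n}J(y)\prod_i|f(y_i)|\,dy>0 .$$
So no signed sum of them vanishes, and $\Phi(t)\ne\Phi(s)$. ∎

**Lemma 7.** *Let $\gamma\in C^n(I;\mathbb R^n)$ be convex, let $[a,b]\subset I$, and suppose that $\gamma([a,b])$ lies in no hyperplane. There are smooth curves $\gamma_\varepsilon$ on $(a,b)$ that converge to $\gamma$ in $C^n$ on compact subsets, such that an invertible affine image of each $\gamma_\varepsilon$ consists of at most $1+n(n-1)/2$ Pólya arcs.*

*Proof.* Let $K_\varepsilon$ be the Gaussian of variance $\varepsilon$, and define on $\mathbb R$
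$$\gamma_\varepsilon=\frac{K_\varepsilon*(\gamma1_{[a,b]})}{K_\varepsilon*1_{[a,b]}} .$$
The convergence as $\varepsilon\to0$ is standard. If $\ell$ is a nonzero affine function, then $\ell\circ\gamma_\varepsilon(t)$ is a positive smooth multiple of
$$\int_a^be^{ts/\varepsilon}e^{-s^2/2\varepsilon}\,\ell(\gamma(s))\,ds .$$
By convexity there are $c_1,\dots,c_k$, with $k\le n$, such that $\ell(\gamma(s))\prod_i(s-c_i)$ has one sign on $[a,b]$. This function is not identically zero. Applying $\prod_i(\varepsilon\partial_t-c_i)$ to the integral therefore gives a function without zeros. By Rolle's theorem, $\ell\circ\gamma_\varepsilon$ has at most $n$ real zeros, counted with multiplicity.

It follows that the map sending $\ell$ to the $n$-jet of $\ell\circ\gamma_\varepsilon$ at $a$ is bijective. For $1\le k\le n$, choose $f_k=\ell_k\circ\gamma_\varepsilon$ vanishing at $a$ to order exactly $n+1-k$, and put $f_{n+1}=1$. Then $(\ell_1,\dots,\ell_n)$ is an invertible affine map.

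If $W(f_1,\dots,f_k)$ vanished at some $t>a$, a nontrivial combination of $f_1,\dots,f_k$ would vanish to order at least $k$ at $t$ and at least $n+1-k$ at $a$. This is impossible. So $(f_1,\dots,f_{n+1})$ is a Pólya system on $(a,b)$. By Lemma 5,
$$W(f_1',\dots,f_k')=\pm W(f_1,\dots,f_k,f_{n+1})$$
has at most $n-k$ zeros. Deleting these zeros for all $k\le n$ splits the curve $(f_1,\dots,f_n)$ into the required Pólya arcs. ∎

## 3. A two-level estimate

In this section $n\ge3$ and $\gamma$ is a smooth Pólya arc. Let $F,G$ be measurable, relatively compact subsets of $I$, not necessarily disjoint. Suppose that, for some positive numbers $\alpha_j,\beta_j$,
$$\alpha_j\le\sigma_j\le2\alpha_j\ \text{ on }F,\qquad \beta_j\le\sigma_j\le2\beta_j\ \text{ on }G\qquad(1\le j\le n).$$
Define $\Delta\in\mathbb R^n$ by $\Delta_j=\log_2(\beta_j/\alpha_j)$.

**Proposition 8.** *If $|u|\le1_F$, $|w|\le1_G$ and $\lambda>0$, then*
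$$\big|\{x:|Tu(x)|>\lambda,\ |Tw(x)|>\lambda\}\big|\lesssim\lambda^{-p_n}\,2^{-c|\Delta|}\Big(\int_F\frac{dt}\tau+\int_G\frac{dt}\tau\Big).$$

### 3.1. Lower bounds for the Jacobian

Let
$$\phi(t)=|F\cap(-\infty,t]|,\qquad \psi(t)=|G\cap(-\infty,t]|.$$
The nondecreasing map $\phi$ pushes Lebesgue measure on $F$ forward to Lebesgue measure on $[0,|F|]$. The same holds for $\psi$ and $G$.

For $t\in F^{n-1}\times G$, put $y_i=\phi(t_i)$ for $i\le n-1$, and $y_n=y_{n-1}+1$. If $y_n\le|F|$, let $z$ be the least point with $\phi(z)=y_n$, and put
$$d_i=y_{i+1}-y_i\quad(1\le i\le n-2),\qquad d_{n-1}=\psi(t_n)-\psi(z).$$
Let $\mathcal A$ be the set of $t\in F^{n-1}\times G$ for which $y_n\le|F|$ and all $d_i\ge1$. On $\mathcal A$ we have $t_1<\dots<t_{n-1}<z<t_n$. The point $z$ depends only on $t_{n-1}$. Integrating in $t_n,t_{n-1},\dots,t_1$ in turn therefore gives
$$\int_{\mathcal A}(d_1\cdots d_{n-1})^{-13/12}\,dt\lesssim|F|. \tag{6}$$

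**Lemma 9.** *For $t\in\mathcal A$ and $1\le j\le n$,*
$$J(t)\gtrsim\alpha_1\cdots\alpha_n\,2^{\Delta_j}\,Y_j,\qquad Y_j:=V(y_1,\dots,y_{n-1})\;d_{n-1}^{\,j-1}\prod_{i=j}^{n-1}(y_n-y_i).$$

*Proof.* In (4), keep only the patterns with the following two properties:

- the last entry of each of the rows $1,\dots,j$ lies in $G\cap(z,\infty)$;
- all other entries lie in $F\cap(-\infty,z)$.

Put $\alpha_0=\beta_0=1$. Then $\rho_r\sim\alpha_r/\alpha_{r-1}$ on $F$ and $\rho_r\sim\beta_r/\beta_{r-1}$ on $G$. On the retained patterns, the integrand is thus comparable to
$$\prod_{r=1}^n\Big(\frac{\alpha_r}{\alpha_{r-1}}\Big)^{n+1-r}\ \prod_{r=1}^j\frac{\beta_r/\beta_{r-1}}{\alpha_r/\alpha_{r-1}}=\alpha_1\cdots\alpha_n\,\frac{\beta_j}{\alpha_j}.$$

It remains to bound the measure of these patterns from below. Every interlacing condition between an entry to the left of $z$ and an entry to the right of $z$ holds automatically. So the measure is a product of two factors.

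The entries to the right of $z$ need only form a decreasing sequence in $G$ starting at $t_n$. They contribute $d_{n-1}^{j-1}/(j-1)!$.

For the entries to the left of $z$, use $\phi$ as a coordinate. If $j=n$, they form a pattern with top row $(y_1,\dots,y_{n-1})$, and (5) finishes the proof.

If $j<n$, the left entries in rows $1,\dots,j$ form the first $j$ rows of such a pattern. Call the $j$th row $(\xi_1,\dots,\xi_{n-j})$. Interlacing gives $\xi_i\le y_{i+j-1}$. The remaining rows complete a pattern with top row $(\xi_1,\dots,\xi_{n-j},y_n)$. By (5), their measure is
$$c\,V(\xi)\prod_{i=1}^{n-j}(y_n-\xi_i)\ge c\,V(\xi)\prod_{i=j}^{n-1}(y_n-y_i).$$
By (5) again, the integral of $V(\xi)$ over rows $2,\dots,j$ is a constant multiple of $V(y_1,\dots,y_{n-1})$. ∎

Put $P=d_1\cdots d_{n-2}$. All differences $y_k-y_i$ with $k>i$ are at least $1$. Also $y_n-y_i\ge d_i$ for $i\le n-2$. Since $n\ge3$, it follows that
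$$Y_1\ge P^2,\qquad Y_j\ge P,\qquad Y_n\ge P\,d_{n-1}^2 .$$
Take the geometric mean of the corresponding bounds in Lemma 9, with weights $\frac16,\frac16,\frac23$. For every $j$ this gives
$$J(t)\gtrsim\alpha_1\cdots\alpha_n\,2^{L_j(\Delta)}(d_1\cdots d_{n-1})^{7/6},\qquad L_j(\Delta)=\frac{\Delta_1+\Delta_j+4\Delta_n}6 . \tag{7}$$

### 3.2. Proof of Proposition 8

*Step 1: normalizations.* If all $L_j(\Delta)$ vanish, then the $\Delta_j$ are equal, and hence zero. So $\max_j|L_j(\Delta)|\ge c|\Delta|$. Interchanging $(F,u)$ and $(G,w)$ changes the sign of $\Delta$. We may therefore assume that $L_j(\Delta)\ge c|\Delta|$ for some $j$.

Replacing $\gamma(t)$ by $\gamma(\theta t)$, $\theta>0$, leaves $\Delta$ unchanged. It divides $Tu$ and $Tw$ by $\theta$, and divides $\int dt/\tau$ by $\theta^{p_n}$. So we may assume that $\lambda=8n$.

Suppose that $|Tu(x)|>8n$ and $|Tw(x)|>8n$. By continuity there is $z_0$ with $|T(u1_{t<z_0})(x)|=4n$. Then $|T(u1_{t>z_0})(x)|\ge4n$ as well. At least one of the two corresponding parts of $Tw(x)$ has modulus at least $4n$. Reversing the parameter preserves our hypotheses and $\Delta$. So it suffices to estimate the measure of the set $X$ of those $x$ for which some $z_0=z_0(x)$ satisfies
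$$|T(u1_{t<z_0})(x)|\ge4n,\qquad |T(w1_{t>z_0})(x)|\ge4n .$$

*Step 2: separated intervals.* For an interval $R\subset[0,\infty)$, put $u_R=u1_{\phi^{-1}(R)}$ and $w_R=w1_{\psi^{-1}(R)}$. Then $|Tu_R|\le|R|$ and $|Tw_R|\le|R|$.

Fix $x\in X$. The function $S(y)=Tu_{[0,y)}(x)$ is $1$-Lipschitz, with $S(0)=0$ and $|S(\phi(z_0))|\ge4n$. For $0\le k\le2n-2$, let $m_k$ be the least nonnegative integer with $|S(m_k)|\ge2k$. Then $|S(m_k)|<2k+1$, and
$$0=m_0<m_1<\dots<m_{2n-2}\le\phi(z_0).$$
For $1\le i\le n-1$, put $R_i=[m_{2i-2},m_{2i-1})$. Put $R_n=[m,m')$, where $m=\lceil\psi(z_0)\rceil+1$ and $m'$ is an integer larger than both $m$ and $|G|$. Then
$$|Tu_{R_i}(x)|\ge1\quad(i\le n-1),\qquad |Tw_{R_n}(x)|\ge4n-2\ge1 . \tag{8}$$

*Step 3: dyadic intervals.* By a dyadic interval we mean one of length at least $1$. Let $R=[a,b)$ have integer endpoints. Consider the maximal dyadic intervals $Q\subset R$ with
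$$|Q|\le\operatorname{dist}(Q,b+1).$$
They partition $R$, since all unit intervals in $R$ qualify.

There are at most three of each length $L$. Indeed, the parent of a maximal $Q=[y,y+L)$ does not qualify. This forces either $a\le y<a+L$ or $b+1-4L<y\le b+1-2L$.

By symmetry, there is a second such partition, with $|Q|\le\operatorname{dist}(Q,a-1)$. Use the first partition for $R_1$ and the second for $R_2,\dots,R_n$.

Let $\eta=1/48$. In each partition $\sum_Q|Q|^{-\eta}\lesssim1$. By (8), we can choose members $Q_i\subset R_i$ with
$$|Tu_{Q_i}(x)|\gtrsim|Q_i|^{-\eta}\quad(i\le n-1),\qquad |Tw_{Q_n}(x)|\gtrsim|Q_n|^{-\eta}. \tag{9}$$

For any tuple $\mathbf Q=(Q_1,\dots,Q_n)$ of dyadic intervals, let
$$B_{\mathbf Q}=\prod_{i=1}^{n-1}\big(F\cap\phi^{-1}(Q_i)\big)\times\big(G\cap\psi^{-1}(Q_n)\big).$$
Call $\mathbf Q$ *admissible* if $B_{\mathbf Q}\subset\mathcal A$ and, at every point of $B_{\mathbf Q}$,
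$$|Q_1|\le d_1,\qquad |Q_i|\le d_{i-1}\quad(2\le i\le n). \tag{10}$$
This definition does not involve $x$.

The tuple in (9) is admissible. To check this, let $t\in B_{\mathbf Q}$. The gaps between $R_1,\dots,R_{n-1}$ have length at least $1$, so our choice of partitions gives (10) for $Q_1,\dots,Q_{n-1}$. Moreover
$$y_n<m_{2n-3}+1\le m_{2n-2}\le\phi(z_0).$$
So $z$ exists and $z<z_0$. Hence $\psi(z)\le m-1$, and $d_{n-1}\ge\operatorname{dist}(Q_n,m-1)\ge|Q_n|$. In particular all $d_i\ge1$, so $t\in\mathcal A$.

*Step 4: Plancherel.* We have shown that
$$1_X\lesssim\sum_{\mathbf Q\text{ admissible}}\Big(\prod_i|Q_i|^{2\eta}\Big)\,\big|Tu_{Q_1}\cdots Tu_{Q_{n-1}}\,Tw_{Q_n}\big|^2 .$$
Integrate this and apply Lemma 6. For each choice of the lengths $|Q_1|,\dots,|Q_n|$, a point $t$ lies in at most one $B_{\mathbf Q}$. Summing over the lengths allowed by (10), and then using (7) and (6), we obtain
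$$|X|\lesssim\sum_{\mathbf Q}\prod_i|Q_i|^{2\eta}\int_{B_{\mathbf Q}}\frac{dt}{J(t)}\lesssim\int_{\mathcal A}\frac{(d_1\cdots d_{n-1})^{1/12}}{J(t)}\,dt\lesssim2^{-c|\Delta|}\frac{|F|}{\alpha_1\cdots\alpha_n}.$$
Since $\tau\sim\alpha_1\cdots\alpha_n$ on $F$, the proposition follows. ∎

## 4. Proof of Theorem 1

First let $\gamma$ be a smooth Pólya arc. By density, it suffices to prove (2) for nonzero $g\in C_c(I)$. Choose a smooth positive function $h\ge|g|$ with $\|h\|_{L^{p_n}(\mu)}\le2\|g\|_{L^{p_n}(\mu)}$.

Reparametrize the curve so that $h\,d\mu=dt$. In the new parameter, $h=\tau^{-1/\kappa}$ and $Eg=Tu$, where $u=g/h$ satisfies $|u|\le1$. Since $p_n=\kappa+1$,
$$\int_I\frac{dt}\tau=\int_Ih^{p_n}\,d\mu\lesssim\|g\|_{L^{p_n}(\mu)}^{p_n}. \tag{11}$$

For $k\in\mathbb Z^n$, define in the new parameter
$$F_k=\{t\in\operatorname{supp}u:\ 2^{k_j}\le\sigma_j(t)<2^{k_j+1}\text{ for all }j\},\qquad u_k=u1_{F_k}.$$
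Only finitely many $F_k$ are nonempty.

Suppose that $|Tu(x)|>\lambda$, and choose $k$ maximizing $|Tu_k(x)|$. The series $\sum_l(1+|k-l|)^{-n-1}$ converges, so some $l$ satisfies
$$|Tu_k(x)|\ge|Tu_l(x)|>c\lambda(1+|k-l|)^{-n-1}.$$
Apply Proposition 8 to each pair $(k,l)$, with $\Delta=l-k$. This gives
$$|\{|Tu|>\lambda\}|\lesssim\lambda^{-p_n}\sum_{k,l}(1+|k-l|)^{(n+1)p_n}\,2^{-c|k-l|}\Big(\int_{F_k}\frac{dt}\tau+\int_{F_l}\frac{dt}\tau\Big)\lesssim\lambda^{-p_n}\int_I\frac{dt}\tau .$$
By (11), this is (2) for smooth Pólya arcs.

Now let $\gamma$ be convex, and let $g$ be continuous with compact support in $(a,b)$, where $[a,b]\subset I$. If $\gamma([a,b])$ lies in a hyperplane, then $\mu$ vanishes on $[a,b]$ and there is nothing to prove.

Otherwise, take the curves $\gamma_\varepsilon$ of Lemma 7. They satisfy (2) uniformly, by affine invariance and the triangle inequality. Their extensions of $g$ converge pointwise to $Eg$, and the corresponding norms of $g$ converge. Fatou's lemma gives (2) for $\gamma$.

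For $N$ convex arcs, use the normability of $L^{p_n,\infty}$ and Hölder's inequality. This costs a factor $N^{1/p_n'}$. Estimate (1) follows for one arc by interpolation, and for $N$ arcs by Hölder's inequality again. ∎

## 5. Proof of Theorem 2

Let $n\ge2$, and put $s=n+1$ and $q=q_n=ns$. We will use the scalar estimate
$$\|Eg\|_{L^q}\lesssim\|g\|_{L^2(\mu)} \tag{12}$$
for smooth Pólya arcs. It follows from Theorem 1 if $n\ge3$, and from Sjölin's theorem if $n=2$.

Regard $U\in L^2(I,dt;\mathbb C^m)$ as the operator $c\mapsto\sum_kc_kU_k$ from $\mathbb C^m$ to $L^2(I,dt)$. Let $\|U\|_{\mathfrak S^s}$ be the $\ell^s$ norm of its singular values. For scalar functions $f$ we have $\|fU\|_{\mathfrak S^s}\le\|f\|_\infty\|U\|_{\mathfrak S^s}$.

Define $\mathcal EU=T(|\tau|^{1/q}U)$ componentwise. We prove that, for a curve consisting of $N$ convex arcs,
$$\big\|\,|\mathcal EU|\,\big\|_{L^q(\mathbb R^n)}\lesssim N\,\|U\|_{\mathfrak S^s}, \tag{13}$$
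uniformly in $m$.

This implies Theorem 2. Indeed, it suffices to treat finitely many $\nu_j\ge0$. The functions $|\tau|^{1/q}g_j$ are orthonormal in $L^2(dt)$. For $U=(\nu_j^{1/2}|\tau|^{1/q}g_j)_j$ we therefore have
$$|\mathcal EU|^2=\sum_j\nu_j|Eg_j|^2,\qquad \|U\|^2_{\mathfrak S^s}=\|\nu\|_{\ell^{s/2}}.$$

Neither side of (13) changes under a unitary change of basis in $\mathbb C^m$, or if zero components are deleted. So we may always write $U=(\lambda_ke_k)_k$, with $\lambda_k>0$ and $(e_k)$ orthonormal.

Until the last paragraph of this section, $\gamma$ is a smooth Pólya arc.

### 5.1. Two geometric lemmas

Call disjoint intervals $I_1,\dots,I_n$ *transverse* if there is a matrix $A$ with $|\det A|=1$ such that
$$|J(t)|\ge\tfrac12(2n)^{-n/2}\prod_i|A\gamma'(t_i)|\qquad\text{for all }t\in I_1\times\dots\times I_n. \tag{14}$$

**Lemma 10.** *There is $M=M(n)$ such that any $M$ disjoint subintervals of $I$ include $n$ that are transverse.*

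*Proof.* Forster's theorem [Fo] states the following. If any $n$ of the vectors $v_1,\dots,v_M\in\mathbb R^n$, $M\ge n$, are linearly independent, then there is an invertible $A$ with
$$\sum_{k=1}^M\frac{Av_k\otimes Av_k}{|Av_k|^2}=\frac Mn\,\mathrm{Id}.$$
Choose a point $t_k$ in the $k$th interval. By Lemma 5, the theorem applies to $v_k=\gamma'(t_k)$. Normalize $|\det A|=1$, and put $e(t)=A\gamma'(t)/|A\gamma'(t)|$.

By Lemma 5, the curve $e$ meets each great hypersphere at most $n-1$ times. Crofton's formula says that its length is $\pi$ times the mean number of such intersections. So its length is less than $\pi n$.

Discard the intervals on which $e$ has length greater than $2\pi n^2/M$. There are at most $M/(2n)$ of these. For the remaining indices,
$$\sum_k e(t_k)\otimes e(t_k)\ge\frac M{2n}\,\mathrm{Id}.$$
By the Cauchy–Binet formula, some $n$ of the remaining vectors $e(t_k)$ have determinant at least $(2n)^{-n/2}$ in modulus. Moving each point within its interval changes this determinant by at most $2\pi n^3/M$. Taking $M\ge4\pi n^3(2n)^{n/2}$ gives (14). ∎

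**Lemma 11.** *Let $|\det A|=1$, and put*
$$v_A=|A\gamma'|,\qquad \omega_A=(\tau/v_A^n)^{2/(n(n-1))}.$$
*Then $\int_I\omega_A\,dt\lesssim1$.*

*Proof.* Define $\tilde\gamma$ by $\tilde\gamma'=(\omega_A/v_A)\gamma'$. This multiplies $W_j$ by $(\omega_A/v_A)^j$, so $\tilde\gamma$ is a smooth Pólya arc. Its torsion is $\omega_A^n\tau/v_A^n=\omega_A^\kappa$. Thus its affine arclength measure is $\omega_A\,dt$. This is also the Euclidean arclength measure of $A\tilde\gamma$.

Let $I_0\subset I$ be a compact interval, and put $\Omega=\int_{I_0}\omega_A$. The extension of $1_{I_0}$ along $\tilde\gamma$ has modulus at least $\Omega/2$ at all points $x=A^{\mathsf T}\xi$ with $|\xi|\le1/(10\Omega)$. So (12), applied to $\tilde\gamma$, gives
$$\Omega^{1-n/q}\lesssim\Omega^{1/2}.$$
Since $n/q=1/(n+1)<1/2$, we conclude that $\Omega\lesssim1$. ∎

### 5.2. Two Schatten estimates

**Lemma 12.** *If $U^1,\dots,U^n$ are supported in transverse, relatively compact intervals $I_1,\dots,I_n$, then*
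$$\Big\|\prod_{i=1}^n|\mathcal EU^i|\Big\|_{L^s}\lesssim\prod_{i=1}^n\|U^i\|_{\mathfrak S^s}.$$

*Proof.* Order the intervals from left to right, and let $A$ be as in (14). Write $U^i=(\lambda_{ik}e_{ik})_k$, normalized so that $\sum_k\lambda_{ik}^s=1$. For $0\le\operatorname{Re}\zeta\le1$, put
$$U^i_\zeta=v_A^{\zeta/2}\,\omega_A^{(1-\zeta)/2}\,\big(\lambda_{ik}^{s\zeta/2}e_{ik}\big)_k,\qquad H_\zeta=TU^1_\zeta\otimes\dots\otimes TU^n_\zeta .$$
The weights are bounded above and below on the intervals. So $H_\zeta$ is a bounded analytic family with values in $L^2\cap L^\infty$.

If $\operatorname{Re}\zeta=0$, Bessel's inequality and Lemma 11 give
$$|TU^i_\zeta(x)|^2\le\int_I\omega_A\lesssim1 .$$
Hence $\|H_\zeta\|_\infty\lesssim1$.

If $\operatorname{Re}\zeta=1$, apply Lemma 6 to each component of $H_\zeta$. By (14),
$$\|H_\zeta\|_2^2=\int\frac{\prod_iv_A(t_i)}{J(t)}\prod_i\Big(\sum_k\lambda_{ik}^s|e_{ik}(t_i)|^2\Big)\,dt\lesssim1 .$$

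Complex interpolation gives $\|H_{2/s}\|_s\lesssim1$. At $\zeta=2/s$ the weight is
$$v_A^{1/s}\,\omega_A^{(n-1)/(2s)}=\tau^{1/(ns)}=\tau^{1/q}.$$
Therefore $|H_{2/s}|=\prod_i|\mathcal EU^i|$. ∎

**Lemma 13.** *If $U=(\lambda_ke_k)_k$ and $S\subset I$ is measurable, then*
$$\|1_SU\|_{\mathfrak S^s}^s\le\int_S\sum_k\lambda_k^s|e_k|^2\,dt .$$

*Proof.* Let $(f_l)$ be orthonormal left singular vectors of $1_SU$ belonging to its nonzero singular values. They vanish outside $S$, so the squared singular values are $\sum_k\lambda_k^2|\langle e_k,f_l\rangle|^2$. Since $\sum_k|\langle e_k,f_l\rangle|^2\le1$ and $s\ge2$, Jensen's inequality gives
$$\|1_SU\|^s_{\mathfrak S^s}\le\sum_k\lambda_k^s\sum_l|\langle1_Se_k,f_l\rangle|^2 .$$
Now apply Bessel's inequality. ∎

### 5.3. Proof of (13)

Fix $m$ and a compact interval $I_0\subset I$. Let $\mathbf C$ be the best constant in the inequality $\|\,|\mathcal EU|\,\|_q\le\mathbf C\|U\|_{\mathfrak S^s}$ for $\mathbb C^m$-valued $U$ supported in $I_0$. It is finite, by (12) applied to each component. We show that $\mathbf C\lesssim1$.

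Let $\|U\|_{\mathfrak S^s}=1$, and let $K\ge M$ be an integer. The measure $\sum_k\lambda_k^s|e_k|^2dt$ has total mass $1$ and no atoms. Divide $I_0$ into $K$ intervals of mass $1/K$. By Lemma 13, the restrictions $U^1,\dots,U^K$ of $U$ to these intervals satisfy
$$\|U^k\|_{\mathfrak S^s}^q\le K^{-q/s}=K^{-n}.$$

At a given $x$, consider $M$ indices with the largest values of $|\mathcal EU^k(x)|$. By Lemma 10, some $n$ of them belong to transverse intervals. The geometric mean of these $n$ values dominates every value outside the chosen $M$. Hence
$$|\mathcal EU|\le M\Big(\sum_k|\mathcal EU^k|^q\Big)^{1/q}+K\sum_{(k_1,\dots,k_n)\text{ transverse}}\ \prod_i|\mathcal EU^{k_i}|^{1/n}.$$
Take $L^q$ norms and apply Lemma 12, recalling that $q=ns$. Taking the supremum over $U$ gives
$$\mathbf C\le MK^{(1-n)/q}\,\mathbf C+C_nK^{n+1}.$$
Choose $K=K(n)$ so that $MK^{(1-n)/q}\le1/2$. Then $\mathbf C\lesssim1$, independently of $m$ and $I_0$. This proves (13) for smooth Pólya arcs.

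Inequality (13) is affine invariant, and restricting $U$ to an interval does not increase its Schatten norm. So (13) holds uniformly for the curves $\gamma_\varepsilon$ of Lemma 7. For $U$ compactly supported in $(a,b)$, the corresponding extensions converge pointwise to $\mathcal EU$. As in §4, Fatou's lemma and density give (13) for every convex curve. The triangle inequality gives it for $N$ convex arcs. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* In the basis $\gamma'(t_0),\dots,\gamma^{(n)}(t_0)$, all the Wronskians $W_j$ equal $1$ at $t_0$. So $\gamma$ is convex near $t_0$. By compactness, it consists of finitely many convex arcs.

Apply (13) to $U=\chi|\tau|^{-1/q_n}(|\nu_j|^{1/2}g_j)_j$, first for finite systems. Since $\chi|\tau|^{-1/q_n}$ is bounded, this proves (3) at $(q,r)=(q_n,\frac{n+1}2)$. Bessel's inequality gives
$$\sum_j|T(\chi g_j)(x)|^2\le\|\chi\|_2^2,$$
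which is (3) at $(q,r)=(\infty,\infty)$.

The Riesz–Thorin theorem, applied to the linear map $\nu\mapsto\sum_j\nu_j|T(\chi g_j)|^2$, gives (3) on the whole line $r=q/(2n)$, $q\ge q_n$. Smaller $r$ follow from the inclusions between $\ell^r$ spaces. ∎

*Proof of Corollary 4.* In cases 1 and 2 the curve is analytic away from its poles. If $\tau\equiv0$, the estimates are trivial. Otherwise no $W_j$ vanishes identically, because analytic functions with identically vanishing Wronskian are linearly dependent.

In case 1, each $W_j$ has $O_n(D)$ zeros, and $\gamma$ has at most $nD$ poles. In case 2, $W_j$ is a linear combination of at most $D^j$ powers of $t$, so it has fewer than $D^j$ positive zeros by Descartes' rule. Deleting all these points leaves Pólya arcs, which are convex.

In case 3, every affine function of $\gamma$ has an $n$th derivative of one sign. If it took strictly alternating signs at $n+2$ points, its $n$th divided differences at the first $n+1$ points and at the last $n+1$ points would have opposite signs. This is impossible, so $\gamma$ is convex. ∎
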